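# A short proof of kinetic damping in the weakly interacting Fermi gas, for all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Madsen, Nam, Spohn and Tran proved that, for short kinetic times, the equilibrium two-point time correlation of a weakly interacting lattice Fermi gas decays at the rate predicted by the Boltzmann–Nordheim equation. We give a short, self-contained proof. It does not need their crossing assumption, and it works on every bounded interval of kinetic time. One elementary graph lemma replaces the classification of time-ordered Feynman diagrams, and a semigroup identity replaces the summation of the leading diagrams.

## 1. Introduction

### 1.1 Model and result

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $\Lambda^*=(L^{-1}\mathbb Z/\mathbb Z)^d\subset\mathbb T^d$. Let $a(x)$ be fermionic annihilation operators, and put $a_k=L^{-d/2}\sum_{x\in\Lambda}e^{-2\pi ik\cdot x}a(x)$. The Hamiltonian is

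$$H=\sum_k\omega(k)a_k^*a_k+\frac{\lambda}{2L^d}\sum_{k_1+k_2=k_3+k_4}\widehat V(k_2-k_3)\,a_{k_1}^*a_{k_2}^*a_{k_3}a_{k_4}.$$

Write $\alpha_t(X)=e^{itH}Xe^{-itH}$, and let $\langle\cdot\rangle$ be the Gibbs state at a fixed inverse temperature $\beta$. Put $W(k)=\langle a_k^*a_k\rangle$ and $W^0(k)=(e^{\beta\omega(k)}+1)^{-1}$. The modified dispersion relation, called $\omega^\lambda$ in [MNST], is

$$E(k)=\omega(k)+\frac{\lambda}{L^d}\sum_{q\in\Lambda^*}W(q)\big(\widehat V(0)-\widehat V(k-q)\big),\qquad k\in\mathbb T^d.$$

We study

$$G_k(t)=e^{itE(k)}\langle a_k^*\,\alpha_t(a_k)\rangle .$$

Truncated expectations of creation and annihilation operators are defined by

$$\langle X_1\cdots X_n\rangle=\sum_{\mathcal P}\operatorname{sgn}(\mathcal P)\prod_{B\in\mathcal P}\Big\langle\prod_{i\in B}X_i\Big\rangle^{\mathrm T}.\tag{1}$$

Here $\mathcal P$ runs over partitions into blocks of even size, each block is in increasing order, and $\operatorname{sgn}(\mathcal P)$ is the sign of the permutation listing the blocks consecutively.

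We assume the following for small $\lambda>0$, with constants independent of $\lambda$ and $L$.

**(A1)** The functions $\omega$ and $\widehat V$ are real, even and real-analytic on $\mathbb T^d$.

**(A2)** For $n\ge4$ and every choice of $a^\#\in\{a,a^*\}$ in each factor,
$$\sum_{x\in\Lambda^n,\ x_1=0}\big|\langle a^\#(x_1)\cdots a^\#(x_n)\rangle^{\mathrm T}\big|\le\lambda c_0^n\,n!.$$
Moreover, $\limsup_{L\to\infty}\sum_{x\in\Lambda}|\langle a(0)^*a(x)\rangle-\langle a(0)^*a(x)\rangle_{\lambda=0}|\le2c_0^2\lambda$.

**(A3)** For some $\delta>0$, the propagator $p_s(x)=\int_{\mathbb T^d}e^{2\pi iq\cdot x-isE(q)}dq$ satisfies $\|p_s\|_{\ell^3(\mathbb Z^d)}^3\le C(1+|s|)^{-1-\delta}$.

**(A4)** There is a finite union $M\subset\mathbb T^d$ of closed smooth curves such that
$$\Big|\int_{\mathbb T^d}e^{-is(E(q)\pm E(q-K))}dq\Big|\le\frac{C}{(1+|s|)\operatorname{dist}(K,M)}.$$

These are assumptions (V), (DR1), (L1), (DR2) and (DR3) of [MNST], without the condition $V\ge0$. Their crossing assumption (DR4) is not used.

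With $k_4=k_1+k_2-k_3$, $V_{ij}=\widehat V(k_i-k_j)$, $\omega_j=\omega(k_j)$ and $W_j^0=W^0(k_j)$, define

$$\Sigma^0(k_1,r)=\int_{\mathbb T^{2d}}V_{23}(V_{23}-V_{24})\,e^{ir(\omega_1+\omega_2-\omega_3-\omega_4)}\big(W^0_3W^0_4-W^0_2W^0_4+W^0_2(1-W^0_3)\big)\,dk_2\,dk_3,$$

$$\nu(k)=\int_0^\infty\Sigma^0(k,r)\,dr.\tag{2}$$

**Theorem.** *Let $d\ge4$ and assume (A1)–(A4). Then (2) converges absolutely and $\nu$ is continuous. For every $\tau_*<\infty$,*

$$\lim_{\lambda\to0}\ \limsup_{L\to\infty}\ \sup_{k\in\Lambda^*}\ \sup_{|\tau|\le\tau_*}\Big|G_k(\tau/\lambda^2)-W^0(k)\,e^{-|\tau|\operatorname{Re}\nu(k)-i\tau\operatorname{Im}\nu(k)}\Big|=0.$$

This contains the main theorem of [MNST]. By translation invariance, their correlation function satisfies $L^{-d}Q^\lambda(k',k,\tau)=\mathbf 1(k+k'=0)\,G_k(\tau/\lambda^2)$ for $k,k'\in\Lambda^*$. Continuity of $W^0$ and $\nu$ then allows rounding $k\in\mathbb T^d$ to $[k]\in\Lambda^*$.

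Two misprints in their statement should be noted. First, their formula for $\nu$ has an extra overall minus sign. The formula for $\operatorname{Re}\nu$ printed directly after it agrees with (2), and the bound $|G_k|\le W(k)$ forces $\operatorname{Re}\nu\ge0$. Second, rounding down does not commute with $k\mapsto-k$, so their indicator must be read as $\mathbf 1([k]+[k']=0)$.

### 1.2 Earlier work and what is new

Lukkarinen and Spohn predicted this limit in [LS09] and proved its short-time analogue for the discrete nonlinear Schrödinger equation in [LS11]. To our knowledge, the only previous proof for fermions is [MNST]; see [LP] for a recent account of the field. That proof covers small $|\tau|$, assumes (DR4), and imports the momentum-graph theory of [LS11]. Long kinetic times were reached for the continuum nonlinear Schrödinger equation in [DH2], and for equilibrium correlations of hard spheres in [BGSS].

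The theorem above removes the restriction to short times and the crossing assumption. The proof has three new simplifications.

1. **One graph lemma handles all subleading pairings.** We remove the time ordering at logarithmic cost, after which vertices can be integrated in any connected order. Lemma 4 shows that every non-melonic pairing has an order that gains a power of $\lambda$. We need no time-slice resolvents, and no separate treatment of partially paired, crossing and nested graphs.
2. **The cutoff error needs no case analysis.** We condition on the singular momentum transfer, which splits one vertex in two (Proposition 3).
3. **The leading diagrams are never summed.** They factorize between past and future, which gives a semigroup law. A second-order calculation then identifies the exponent. We need neither the twenty leading motives nor their cancellations.

Several ideas are borrowed. The cutoff, the subtraction of contractions, the use of stationarity, the counting of free momenta and the $\ell^3$ estimate come from [LS11]. Restarting an expansion on short time intervals goes back to [EY], and pruning rapidly growing trees to [BGS, BGSS]. Viewing a pair of trees as an unordered four-valent graph is the "molecule" viewpoint of [DH1], whose regular couples correspond to our melonic diagrams. The word "melonic" comes from tensor and SYK models; see [BNT]. Lemma 4 is in the spirit of the work of Thomassen and Toft on non-separating cycles [TT]. No result from these papers is used below.

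## 2. Dyson terms and diagrams

### 2.1 Conventions

We may assume $\tau_*\ge1$, $\delta\le1$ and $M=-M$. Taking $K=0$ in (A4) shows that $0\in M$. Reflection symmetry of $H$ makes $W$ and $E$ even. Put

$$T=\tau_*\lambda^{-2},\qquad\ell=\log(1/\lambda),\qquad\varepsilon=\lambda^{3/4},\qquad M_\varepsilon=\{K:\operatorname{dist}(K,M)<\varepsilon\}.$$

Throughout, $\lambda$ is small and $L\ge L_0(\lambda)\ge1/\lambda$. Constants $C$ depend only on the model and on $\tau_*$. All estimates, including $o(1)$ as $\lambda\to0$, are uniform in $L$, momenta and times.

We write $x\preceq y$ if $x\le\exp(C\ell^{3/4}\log\ell)\,y$. This factor is $\lambda^{-o(1)}$. We only expand to orders $n=O(\ell^{3/4})$, so $n!\,(C\ell)^{Cn}\preceq1$.

For $F(q)=\sum_{x\in\Lambda}c_xe^{-2\pi iq\cdot x}$ on $\Lambda^*$, let $\|F\|_{\mathrm w}=\sum_x|c_x|$. This norm is submultiplicative and dominates the supremum norm. By (A1) and (A2),

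$$\|W-W^0\|_{\mathrm w}\le C\lambda,\qquad\|W\|_{\mathrm w}\le C,\qquad W\ge1/C.\tag{3}$$

The derivatives of $E$ are bounded uniformly in $L$. So for fixed $\lambda$ and $|s|\le\lambda^{-3}$, the function $p_s$ decays rapidly in $x$, uniformly in $L$. If $L_0(\lambda)$ is large enough, then for these $s$, and with larger constants, (A3) holds for the periodization of $p_s$ and (A4) holds for the Riemann sum over $\Lambda^*$.

In particular, for $|\rho_j|\le\lambda^{-3}$,

$$\Big\|L^{-2d}\sum_{q_1+q_2+q_3=\,\cdot}\ \prod_{j=1}^3e^{i\rho_jE(q_j)}F_j(q_j)\Big\|_{\mathrm w}\le C\sum_{j=1}^3(1+|\rho_j|)^{-1-\delta}\ \prod_{j=1}^3\|F_j\|_{\mathrm w}.\tag{4}$$

Indeed, the Fourier coefficients of the convolution are the products of those of its three factors. Hölder's and Young's inequalities bound the left side by $\prod_j\|p_{\rho_j}\|_3\|F_j\|_{\mathrm w}$, with $p$ periodized.

Finally, $M$ is covered by $O(1/\varepsilon)$ balls of radius $\varepsilon$, so

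$$L^{-d}\,|M_\varepsilon\cap\Lambda^*|\le C\varepsilon^{d-1}\le C\lambda^{9/4}.\tag{5}$$

This is the only place where $d\ge4$ is used.

### 2.2 The equation of motion

Put $a_q^+=a_q$ and $a_q^-=a_{-q}^*$. The anticommutation relations give

$$i[H,a_q^\sigma]=-i\sigma\omega(q)a_q^\sigma-\frac{i\sigma\lambda}{L^d}\sum_{q_1+q_2+q_3=q}U_\sigma\,a_{q_1}^-a_{q_2}^\sigma a_{q_3}^+,$$

where $U_+=\widehat V(q_1+q_2)$ and $U_-=\widehat V(q_2+q_3)$. Let $\chi=1$ if no two of the four momenta $-q,q_1,q_2,q_3$ have their sum in $M_\varepsilon$, and let $\chi=0$ otherwise. Write

$${:}X_1X_2X_3{:}=X_1X_2X_3-\langle X_1X_2\rangle X_3+\langle X_1X_3\rangle X_2-\langle X_2X_3\rangle X_1.$$

On formal noncommutative polynomials in the letters $a_q^\sigma$, define three derivations by $D_0a_q^\sigma=-i\sigma E(q)a_q^\sigma$ and

$$Da_q^\sigma=-\frac{i\sigma\lambda}{L^d}\sum\chi\,U_\sigma\,a_{q_1}^-a_{q_2}^\sigma a_{q_3}^+,\qquad D'a_q^\sigma=-\frac{i\sigma\lambda}{L^d}\sum(1-\chi)\,U_\sigma\,{:}a_{q_1}^-a_{q_2}^\sigma a_{q_3}^+{:}\,.$$

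The subtracted contractions are supported where $\chi=0$, and they add up to the shift $E-\omega$. Hence, when polynomials are evaluated as operators,

$$i[H,X]=(D_0+D+D')X.\tag{6}$$

We use the norm $\|X\|=\langle X^*X\rangle^{1/2}$. It is invariant under $\alpha_t$.

Let $\mathcal U_s=e^{sD_0}$ and $D(s)=\mathcal U_{-s}D\,\mathcal U_s$. Thus $D(s)$ is $D$ with the additional phase $e^{is\Theta}$, where

$$\Theta=-\sigma E(q)-E(q_1)+\sigma E(q_2)+E(q_3).\tag{7}$$

Fix $k\in\Lambda^*$. A **Dyson term** of order $n\le\ell^{3/4}$ is a polynomial

$$Y=\int_\Delta D(s_n)\cdots D(s_1)\,a_k\,ds,\qquad\Delta=\{s\in I_1\times\dots\times I_n:\ s_1<\dots<s_n\},$$

where the $I_i\subset[-T,T]$ are intervals. We also allow all the inequalities to be reversed. The Dyson term of order zero is $a_k$.

### 2.3 Diagrams

By the Leibniz rule, $D(s_n)\cdots D(s_1)a_k$ is a sum over ternary trees with $n$ vertices, numbered so that each vertex comes after its parent. The top edge carries $a_k$. The $2n+1$ loose edges, or leaves, carry the letters of the resulting monomial. The adjoint has the same description, with top letter $a_{-k}^-$.

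For Dyson terms $Y',Y$ of orders $n',n$, expand $\langle Y'^*Y\rangle$ by (1). A **diagram** consists of a left tree, a right tree, and a partition $\mathcal P$ of their leaves into even blocks. By translation invariance and (A2), a block $B$ contributes

$$L^{-d(|B|/2-1)}\ \mathbf 1\Big(\sum_{i\in B}q_i=0\Big)\,c_B,\qquad|c_B|\le C^{|B|}|B|!.$$

For a pair, $c_B$ is $W(q)$ if the signs are $(-,+)$, is $1-W(q)$ if they are $(+,-)$, and is zero otherwise. Both the number of diagrams and $\prod_B|c_B|$ are $\preceq1$.

A diagram defines a multigraph $\Gamma$. Attach the two top edges to a root $o$. Join the leaves of each pair into one edge. Attach the leaves of each larger block to a new *cluster vertex*. Then

$$\Gamma\text{ is connected, all valences are even, and }o\text{ has valence two.}\tag{8}$$

Consider any multigraph satisfying (8), and a set $S$ of non-root vertices. Let $b(S)$ be the cycle rank (edges minus vertices plus components) of the subgraph induced on $S$. For each component $\mathcal C$ of $S$, the number $\partial\mathcal C$ of edges leaving it is even and positive. Counting half-edges gives

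$$b(S)=\sum_{v\in S}\Big(\frac{\operatorname{val}v}{2}-1\Big)-\phi(S),\qquad\phi(S):=\sum_{\mathcal C}\Big(\frac{\partial\mathcal C}{2}-1\Big)\ge0.\tag{9}$$

The set $S_0$ of all non-root vertices has at most two edges leaving it. It is therefore connected, and $\phi(S_0)=0$.

A *flow* assigns a momentum in $\Lambda^*$ to each oriented edge, and reversing an edge changes the sign. The values at $o$ are prescribed, as is the net outflow at every other vertex. These outflows are zero except in the proof of Proposition 3(b). Choosing momenta freely outside a spanning tree proves the following fact.

**(F)** *On a connected multigraph of cycle rank $b$, the number of momentum assignments with given net outflows is $L^{db}$ if the outflows sum to zero, and is zero otherwise.*

By (F) and (9), the powers of $L$ in a diagram combine to the reciprocal of the number of flows. Writing $\mathbb E$ for the uniform average over flows, we obtain

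$$\langle Y'^*Y\rangle=\sum_{\text{diagrams}}\int_{\Delta'\times\Delta}\mathcal A(s)\,ds,\qquad\mathcal A(s)=\operatorname{sgn}(\mathcal P)\ \mathbb E\Big[\prod_v(-i\sigma_v\lambda)\chi_vU_ve^{is_v\Theta_v}\prod_Bc_B\Big].\tag{10}$$

Here $v$ runs over the $n+n'$ tree vertices.

## 3. Power counting

We first remove the time ordering. Put $\psi_t(x)=\min(t,1/|x|)$.

**Lemma 1.** *Suppose that $|I_i|\le2T_i$ and $T_i\ge1$. There is a positive measure $\kappa$ on $\mathbb R^n$, of mass $\preceq1$, such that whenever all $|\Theta_i|\le4\|E\|_\infty$,*

$$\Big|\int_\Delta e^{i\sum_is_i\Theta_i}\,ds\Big|\le\int\prod_i\psi_{T_i}(\Theta_i-\xi_i)\,\kappa(d\xi).$$

*Proof.* By symmetry, assume the times increase. Put $\eta=e^{-\ell^2}$ and $\theta=\mathbf 1_{[0,2T]}*\eta^{-1}\mathbf 1_{[0,\eta]}$. On $[-2T,2T]$, the function $\theta$ agrees with $\mathbf 1_{(0,\infty)}$ outside $[0,\eta]$. So replacing the ordering constraints by $\prod_i\theta(s_{i+1}-s_i)$ changes the integral by at most $n\eta(2T)^{n-1}\le1$. An atom of mass $C^n$ at $\xi=0$ accounts for this error.

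Since $|\widehat\theta(\xi)|\le\min(2T,\,2/|\xi|,\,4/(\eta\xi^2))$, we have $\|\widehat\theta\|_1\le C\ell^2$. Insert the Fourier representation of each $\theta$. The time integrals now factorize, and the $i$-th is at most $2\psi_{T_i}(\Theta_i-\xi_i)$, where $\xi_i$ is a linear function of the Fourier variables. ∎

Consequently, the contribution of a diagram to (10) has modulus

$$\preceq\ \sup_\xi\ \mathbb E\prod_vw_v,\qquad w_v=\lambda\,\chi_v\,\psi_{T_v}(\Theta_v-\xi_v).\tag{11}$$

An **exploration** is a sequence $v_1,\dots,v_j$ of distinct tree vertices, each adjacent to $o$ or to an earlier one. Put $S_i=S_0\setminus\{v_1,\dots,v_i\}$ and $f_i=b(S_{i-1})-b(S_i)$. By (9),

$$(f_1-1)+\dots+(f_i-1)=\phi(S_i)\ge0\qquad\text{for every }i.\tag{12}$$

The next lemma uses only (8), and it allows any prescribed outflows for which flows exist.

**Lemma 2.** *Let $1\le T_v\le T$. In any exploration, $f_i\in\{0,1,2\}$ and*

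$$\mathbb E\prod_iw_{v_i}\ \preceq\ \prod_{f_i=0}\lambda T_{v_i}\ \prod_{f_i=1}\frac\lambda\varepsilon\ \prod_{f_i=2}\lambda.\tag{13}$$

*In particular:*

(a) *If all $T_v=T$, the bound is $\preceq\lambda^{\phi(S_j)+n_1/4}$, where $n_1=\#\{i:f_i=1\}$.*

(b) *If $T_{v_1}\ge\dots\ge T_{v_j}\ge\varepsilon^{-2}$, the bound is $\preceq\prod_i\lambda T_{v_i}^{1/2}$.*

*Proof.* Reveal the momenta at $v_1$, then those at $v_2$, and so on. Just before step $i$, divide the four half-edges at $v_i$ into groups:

- a half-edge leading to $o$ or to an earlier vertex is a group by itself;
- the two halves of a loop form a group;
- the half-edges leading into the same component of $S_i$ form a group.

Apply (F) to the components of $S_i$. Conditionally on what has been revealed, the momenta leaving $v_i$ are uniformly distributed, subject only to a prescribed sum in each group. Counting edges and components gives $f_i=\sum(|\text{group}|-1)$. At least one group is a singleton. So the group sizes are $(1,1,1,1)$, $(2,1,1)$ or $(3,1)$, according as $f_i$ is $0$, $1$ or $2$.

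For a real random variable $X$ and $1\le t\le T$, we have the Esseen-type bound

$$\mathbb E\,\psi_t(X)=\int_0^t\mathbb P(|X|<1/u)\,du\le1+2\log T\int_{-T}^T|\mathbb E\,e^{isX}|\,ds.\tag{14}$$

It follows from the Fejér kernel inequality $\mathbf 1(|x|<1/u)\le\frac2u\int_{-u}^u(1-|s|/u)e^{isx}\,ds$.

We now bound the conditional mean of $w_{v_i}$.

- If $f_i=0$, use $w_{v_i}\le\lambda T_{v_i}$.
- If $f_i=1$, two momenta are $q$ and $K-q$, with $q$ uniform and $K$ fixed. If $K\in M_\varepsilon$, then $\chi_{v_i}=0$. Otherwise (A4) and (14) give the bound $C\ell^2\lambda/\varepsilon$.
- If $f_i=2$, three momenta are uniform with a fixed sum. Then (4) and (14) give $C\ell\lambda$, even without the factor $\chi_{v_i}$.

Multiplying these bounds proves (13), and (a) follows from (12). In case (b), the right side of (13) is at most $\prod_i\lambda T_{v_i}^{1/2}\cdot\prod_iT_{v_i}^{-(f_i-1)/2}$. Summation by parts and (12) give $\sum_i(f_i-1)\log T_{v_i}\ge0$, so the second product is at most one. ∎

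This already controls the two remainders of the Duhamel expansion.

**Proposition 3.** *Let $Y$ be a Dyson term.*

(a) *If its last $j$ intervals have length at most $h$, where $\varepsilon^{-2}\le h\le T$, then $\|DY\|\preceq(\lambda^2h)^{j/2}$.*

(b) $\|D'Y\|\preceq\lambda^{17/8}$.

*Proof.* Expand the squared norms into diagrams. Each tree now has an additional last vertex, with no time integral, whose three children are leaves. We call the other tree vertices *ordinary*.

(a) Bound the factor of each additional vertex by $C\lambda$. Explore the ordinary vertices in the order of their numbers, alternating between the trees. Apply Lemma 2(b), with $T_v=h$ for the last $2j$ of them and $T_v=T$ for the others.

(b) By (1), the subtractions in ${:}X_1X_2X_3{:}$ cancel exactly those partitions in which two of $X_1,X_2,X_3$ form a block. So no such block occurs at either additional vertex.

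Bound the factor of one additional vertex by $C\lambda$. Bound that of the other, $v$, by $C\lambda\sum_{i<j}\mathbf 1(q_i+q_j\in M_\varepsilon)$, where $q_1,q_2,q_3$ are the momenta of its children. Fix $i<j$ and put $K=q_i+q_j$.

Split $v$ into two vertices of valence two, one of which holds the leaves $i$ and $j$. The new graph is still connected, because the block containing $i$ also contains a leaf other than $i$ and $j$. It therefore satisfies (8). Flows on the old graph with a given $K$ are exactly flows on the new graph with outflows $\pm K$ at the two new vertices. By (F), their number does not depend on $K$. Thus $K$ is uniformly distributed, and $\mathbb P(K\in M_\varepsilon)\le C\lambda^{9/4}$ by (5).

Conditionally on $K$, Lemma 2(a) in the new graph gives $\mathbb E\prod_{\text{ordinary}}w_u\preceq1$. Hence $\|D'Y\|^2\preceq\lambda^{2+9/4}$. ∎

## 4. Melons

We define lines and melons recursively. A **line** is an alternating sequence

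$$\text{edge, melon, edge, }\dots\text{, melon, edge},$$

possibly a single edge. We call this sequence its *chain*. A **melon** consists of two vertices, called *partners*, joined by three lines with disjoint interiors. Its two neighbouring edges in the chain are attached one to each partner. The simplest melon is a triple edge.

A diagram is **melonic** if all its blocks are pairs and $\Gamma$ is a line from $o$ to $o$.

**Lemma 4.** *Let $\Gamma$ satisfy (8), with every non-root vertex of valence four. If $\Gamma$ is not a line from $o$ to $o$, there is a set $S\subset S_0$ such that $b(S)$ is odd and $\Gamma\setminus S$ is connected.*

*Proof.* We use induction on the number of vertices. A single loop at $o$ is a line, so $S_0\ne\emptyset$, and $b(S_0)=|S_0|\ge1$ by (9). Choose a minimal $S\subset S_0$ such that $b(S)\ge1$ and $\Gamma\setminus S$ is connected.

Call $v\in S$ a boundary vertex if it has a neighbour outside $S$. By minimality, $S\setminus\{v\}$ is then a forest. Thus every boundary vertex lies on every cycle of $S$. Each component of $S$ contains a boundary vertex, so $S$ is connected. Writing $\operatorname{val}_S$ for the valence inside $S$, we have at each boundary vertex

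$$b(S)=b(S)-b(S\setminus\{v\})\le\operatorname{val}_S(v)-1\le2.$$

If $b(S)=1$, we are done. If $b(S)=2$, then boundary vertices have $\operatorname{val}_S=3$, and all other vertices of $S$ have $\operatorname{val}_S=4$. Since $S$ has $|S|+1$ edges, $2(|S|+1)\ge3|S|$. So $S$ consists of two boundary vertices $u,u'$. Neither carries a loop, since deleting the other leaves a forest. They are therefore joined by a triple edge.

Replace $u,u'$ and their five edges by a single edge $e$. The smaller graph is not a line, since otherwise $\Gamma$ would be one. By induction it has a suitable set $S'$. If both ends of $e$ lie in $S'$, use $S'\cup\{u,u'\}$: the cycle rank increases by two and the complement is unchanged. Otherwise use $S'$: its cycle rank is unchanged and its complement remains connected. ∎

Let $\mathcal M(Y',Y)$ be the part of (10) coming from melonic diagrams, **with every $\chi_v$ replaced by $1$**.

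**Proposition 5.** *For any two Dyson terms, $\langle Y'^*Y\rangle=\mathcal M(Y',Y)+O(\lambda^{1/5})$.*

*Proof.* We use (11) and Lemma 2(a). It suffices to bound the error of each diagram by $\preceq\lambda^{1/4}$.

Suppose first that there is a cluster vertex. Explore all tree vertices. The remaining components are single cluster vertices, each of valence at least four. So $\phi\ge1$, and the diagram is $\preceq\lambda$.

Suppose next that the diagram is a non-melonic pairing. Take $S$ from Lemma 4. Explore its complement first, and then $S$. The $f_i$ of the vertices in $S$ add up to the odd number $b(S)$, so one of them equals $1$. The diagram is $\preceq\lambda^{1/4}$.

It remains to remove the cutoffs from a melonic diagram. Use Lemma 1 and $1-\prod_v\chi_v\le\sum_v(1-\chi_v)$. All edges in a chain carry the same momentum. The momenta of the three lines of a melon are uniform subject to their sum, and partners have the same value of $\chi$. Average over the melons one at a time, innermost first. A melon without the factor $1-\chi$ costs at most $\lambda T\cdot C\ell\lambda\le C\ell$, by the cases $f=0$ and $f=2$ of Lemma 2. The melon with that factor costs at most $(\lambda T)^2\cdot C\lambda^{9/4}\le C\lambda^{1/4}$, by (5). ∎

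For melonic diagrams we need bounds without logarithmic losses.

**Proposition 6.** *Let $Y',Y$ have orders $n',n$. If $n+n'$ is odd, then $\mathcal M(Y',Y)=0$. If $n+n'=2m$, the following hold.*

(a) *If all times lie in an interval of length $t$, then $|\mathcal M(Y',Y)|\le(C\lambda^2t)^m$.*

(b) *If at least half of the intervals of $Y$ lie in a common interval of length $T/J$, where $J\ge1$, then $|\mathcal M(Y,Y)|\le(C/\sqrt J)^n$.*

(c) *If $Y$ has times in $[-T,0]$ and $Y'$ has times in $[0,T]$, then the diagrams with two partners in different trees contribute $\preceq\lambda^\delta$ to $|\mathcal M(Y',Y)|$.*

*Proof.* The vertices of a melonic diagram come in pairs of partners, which gives the first assertion.

*Counting.* A *shape* is a diagram with its vertex numbering forgotten. Different numberings of one shape have the same integrand $\mathcal A$ and disjoint time domains. So it suffices to integrate $|\mathcal A|$ once for each shape.

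Writing each melon as "(line, line, line)" encodes a line with $m$ melons by a word of length $4m$ in three symbols. The shape is then determined by marking the half-edges at each vertex as parent and first, second and third child. Hence there are at most $3^{4m}24^{2m}$ melonic shapes.

*The amplitude.* Read the line from the left top edge to the right one. For a melon $\mu$, let $r_\mu$ be the time of its first partner minus that of its second. For $j=1,2,3$, put

$$\rho_{\mu j}=r_\mu-\sum_{\mu'}r_{\mu'},$$

where $\mu'$ runs over the melons in the chain of the $j$-th line of $\mu$. Note that $|\rho_{\mu j}|\le2mT\le\lambda^{-3}$. We claim that, without cutoffs,

$$|\mathcal A(s)|\le(C\lambda^2)^m\prod_\mu\sum_{j=1}^3(1+|\rho_{\mu j}|)^{-1-\delta}.\tag{15}$$

Expand each $U_v$ in its Fourier series. This costs $\|V\|_{\ell^1}$ per vertex and replaces $U_v$ by a product of characters of edge momenta. Apart from the phases $e^{is_v\Theta_v}$, each edge now carries a function of norm $\|\cdot\|_{\mathrm w}\le C$, by (3).

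We may assume that every pair joins opposite signs, since otherwise $\mathcal A=0$. The energy of an edge then enters the phases (7) at its two ends with opposite signs. Draw an arrow towards the end with the plus sign. By (7), each tree vertex has two incoming and two outgoing arrows. So as many arrows enter a melon as leave it, and all arrows along a chain point the same way.

It follows that the chain edges of the $j$-th line of $\mu$ together contribute the phase $e^{\pm i\rho_{\mu j}E(q)}$, where $q$ is their common momentum. Applying (4) to the melons, innermost first, proves (15).

*The time integrals.* Expand the product in (15) into $3^m$ terms. Each term selects one $\rho_\mu=\rho_{\mu j}$ for each melon. The map $(r_\mu)\mapsto(\rho_\mu)$ is triangular with unit diagonal. Each $r_\mu$ is a sum of distinct $\rho_{\mu'}$, so

$$|r_\mu|\le\prod_{\mu'}(1+|\rho_{\mu'}|).\tag{16}$$

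As integration variables, use the $\rho_\mu$ and the time of one freely chosen partner in each melon. The Jacobian is one, and each $\rho_\mu$-integral is bounded. So each melon costs $C\lambda^2$ times the length of the range of its chosen time. This proves (a).

In (b), there are $n$ melons, and at least $n$ of the $2n$ vertices have their times in the short interval. Sum over the at most $4^n$ choices of these vertices. At least $n/2$ melons have such a vertex as a partner and cost $C/J$ each. The others cost $C$.

In (c), fix a melon $\mu$ whose partners lie in different trees. Their times have opposite signs, so its chosen time has modulus at most $\min(T,|r_\mu|)\le T^{1-\delta/2}|r_\mu|^{\delta/2}$. By (16), the $\rho$-integrals still converge, and we gain the factor $T^{-\delta/2}\le\lambda^\delta$. ∎

## 5. Approximating the dynamics

Put $\tilde a(t)=e^{itE(k)}\alpha_t(a_k)$.

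**Proposition 7.** *For $|t|\le T$ there is a sum $P_t=\sum_{n\le\ell^{3/4}}(\operatorname{sgn}t)^n\,Y_n$ such that*

$$\|\tilde a(t)-P_t\|=o(1).$$

*Each $Y_n$ is zero or a Dyson term of order $n$ with all times between $0$ and $-t$. Moreover $Y_0=a_k$, and for $t\ge0$ the domain of $Y_2$ is $\{-t<s_1<s_2<0\}$.*

*Proof.* Let $t\ge0$. Fix an integer $J$ so large that $C/\sqrt J\le1/4$ in Proposition 6(b). Put

$$N_0=\lceil\ell^{2/3}\rceil,\qquad R=\lceil e^{\sqrt\ell}\rceil,\qquad h=\frac{T}{JR},\qquad N(u)=2^{\lceil Ju/T\rceil}N_0.$$

Thus $[0,T]$ is divided into $J$ periods of length $T/J$, and $N$ doubles from one period to the next. For small $\lambda$ we have $2N(u)\le\ell^{3/4}$ on $[0,T]$, and $h\ge\varepsilon^{-2}$.

Call the points $0,h,2h,\dots$ *checkpoints*. We expand up to order $2N(u)$, and at each checkpoint $c$ we discard the terms of order greater than $N(c)$. Precisely, let $\Delta_n(u)$ be the set of $0<s_1<\dots<s_n<u$ such that

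$$s_i>c\quad\text{whenever }c<u\text{ is a checkpoint and }i>N(c).\tag{17}$$

Define

$$Z_n(u)=\int_{\Delta_n(u)}D(s_n)\cdots D(s_1)a_k\,ds,\qquad Z(u)=\sum_{n\le2N(u)}Z_n(u),\qquad\Phi(u)=\alpha_{-u}\big(\mathcal U_uZ(u)\big).$$

Since $\mathcal U_uD(s)=D(s-u)\,\mathcal U_u$, the polynomial $e^{iuE(k)}\mathcal U_uZ_n(u)$ is a Dyson term with times in $[-u,0]$. Set $P_t=e^{itE(k)}\mathcal U_tZ(t)$. By stationarity, $\|\tilde a(t)-P_t\|=\|\Phi(0)-\Phi(t)\|$. We estimate the derivative and the jumps of $\Phi$.

*Between checkpoints.* For $c<u<c+h$ we have $\frac{d}{du}Z_n(u)=D(u)Z_{n-1}(u)$. So (6) gives

$$\frac{d}{du}\Phi(u)=-\alpha_{-u}\Big(D\,\mathcal U_uZ_{2N(u)}(u)+D'\,\mathcal U_uZ(u)\Big).$$

By (17), the last $N_0$ times of $Z_{2N(u)}(u)$ lie in $(c,u)$. Proposition 3 and $N_0\log R\ge\ell^{7/6}$ give

$$\Big\|\frac{d}{du}\Phi(u)\Big\|\preceq(\tau_*/R)^{N_0/2}+\lambda^{17/8}\preceq\lambda^{17/8}.$$

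The integral over $[0,t]$ is therefore $\preceq\lambda^{1/8}$.

*At a checkpoint.* The jump of $Z$ at $c>0$ is $-\sum_{N(c)<n\le2N(c)}Z_n(c)$. Let $(c',c'+T/J]$ be the period containing $c$. Then $c'$ is a checkpoint and $N(c')=N(c)/2$. By (17), more than half of the times of each discarded term lie in this period. Propositions 5 and 6(b) give

$$\|\mathcal U_cZ_n(c)\|^2\le4^{-n}+C\lambda^{1/5}.$$

So the jumps of $\Phi$ have total norm at most $JR\,(2^{-N_0}+C\ell\lambda^{1/10})=o(1)$.

For $t<0$, apply the same argument with $H,D_0,D,D'$ replaced by their negatives. This replaces $D(s)$ by $-D(-s)$. ∎

## 6. Proof of the theorem

Put $g(\tau)=G_k(\tau/\lambda^2)/W(k)$. Stationarity and the Cauchy–Schwarz inequality give $|g|\le1$ and $g(-\tau)=\overline{g(\tau)}$. It therefore suffices to treat $\tau\ge0$.

Extend $\mathcal M$ sesquilinearly to sums of Dyson terms. By stationarity and Propositions 5 and 7, for $0\le t,t'\le T$,

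$$G_k(t+t')=\langle\tilde a(-t')^*\,\tilde a(t)\rangle=\mathcal M(P_{-t'},P_t)+o(1),\tag{18}$$

where $P_0=a_k$.

### Step 1: the semigroup law

Consider a melonic diagram in (18). Call a pair a *link* if it joins the two trees. There is at least one link, because each tree has an odd number of leaves.

Suppose there are several. Then each link lies on a cycle avoiding $o$, so it lies inside a melon $\mu$ of the outermost chain. This melon contains vertices of both trees. Each such vertex is joined to $o$ within its own tree, by a path that must leave $\mu$ through one of the two partners. So the partners of $\mu$ lie in different trees. By Proposition 6(c), all these diagrams together contribute $o(1)$.

Suppose there is exactly one link. It lies on no cycle avoiding $o$, so it belongs to the outermost chain. All other pairs join opposite signs and opposite momenta within one tree. Hence the link joins $a_k^*$ to $a_k$ and has weight $W(k)$. Cutting it gives one diagram of $\mathcal M(P_{-t'},a_k)$ and one of $\mathcal M(a_k,P_t)$. Conversely, any two such diagrams can be joined, so this is a bijection.

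The time integrals and the flow averages factorize. So does the sign, because the sign of a pairing is $(-1)^{\#\text{crossings}}$ and each crossing belongs to exactly one of the two halves. The weight $W(k)$ of the link appears in both halves. These diagrams therefore sum to

$$\frac{\mathcal M(P_{-t'},a_k)\ \mathcal M(a_k,P_t)}{W(k)}.$$

Using (18) for each factor, together with (3), we conclude that

$$g(\tau+\tau')=g(\tau)\,g(\tau')+o(1),\qquad0\le\tau,\tau'\le\tau_*.\tag{19}$$

### Step 2: short kinetic times

Let $t=\tau/\lambda^2$, with $\tau$ below a small constant. By (18), $G_k(t)=\mathcal M(a_k,P_t)+o(1)$. Order zero contributes $W(k)$. Odd orders contribute nothing, and orders $n\ge4$ contribute $O(\tau^2)$ by Proposition 6(a). It remains to compute order two.

Write $k_1=k$, $a_j=a_{k_j}$, $W_j=W(k_j)$ and $\Omega=E(k_1)+E(k_2)-E(k_3)-E(k_4)$. Without the cutoff,

$$D(s_1)a_1=-\frac{i\lambda}{L^d}\sum_{k_1+k_2=k_3+k_4}V_{23}\,e^{-is_1\Omega}\,a_2^*a_3a_4.$$

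Now $D(s_2)$ replaces one of these three letters by three new ones. In a melonic diagram, the other two old letters are paired with two new ones, and the third new letter is paired with $a_k^*$.

For each replaced letter there are two such pairings. They differ by exchanging the two new letters of equal sign. Since $V_{14}=V_{23}$ and $V_{13}=V_{24}$, they combine into the factor $-i\lambda L^{-d}(V_{23}-V_{24})e^{is_2\Omega}$ times the contraction shown below. Brackets enclose the new letters, and equal indices are paired.

| Replaced letter | Monomial | Contraction |
|---|---|---|
| $a_2^*$ | $[a_4^*a_3^*a_1]\,a_3a_4$ | $W_3W_4\,a_1$ |
| $a_3$ | $a_2^*\,[a_4^*a_1a_2]\,a_4$ | $-W_2W_4\,a_1$ |
| $a_4$ | $a_2^*a_3\,[a_3^*a_2a_1]$ | $W_2(1-W_3)\,a_1$ |

Hence order two contributes

$$-\lambda^2\,W(k)\int_0^t(t-r)\,\Sigma(k,r)\,dr,$$

where $\Sigma$ is $\Sigma^0$ with $\omega,W^0$ replaced by $E,W$ and the integrals replaced by averages over $\Lambda^*$.

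By (15) with $m=1$, we have $|\Sigma(k,r)|\le C(1+r)^{-1-\delta}$ for $0\le r\le T$. By (3), the bound $|E-\omega|\le C\lambda$ and convergence of Riemann sums, $\Sigma-\Sigma^0\to0$ uniformly for $k\in\Lambda^*$ and bounded $r$. So the continuous function $\Sigma^0$ satisfies the same decay bound for all $k\in\mathbb T^d$ and $r\ge0$. This proves that (2) converges absolutely and that $\nu$ is continuous. It also gives

$$\Big|\lambda^2\int_0^t(t-r)\Sigma\,dr-\tau\nu(k)\Big|\le\tau_*\int_0^T|\Sigma-\Sigma^0|\,dr+\int_0^\infty\min(\lambda^2r,\tau_*)\,|\Sigma^0|\,dr=o(1).$$

Thus, for small $\tau\ge0$,

$$g(\tau)=1-\nu(k)\tau+O(\tau^2)+o(1).\tag{20}$$

### Step 3: conclusion

Fix a large integer $j$. By (19) and (20), uniformly for $0\le\tau\le\tau_*$,

$$g(\tau)=g(\tau/j)^j+o(1)=\Big(1-\frac{\nu(k)\tau}{j}+O(j^{-2})\Big)^j+o(1)=e^{-\nu(k)\tau}+O(1/j)+o(1).$$

Let $\lambda\to0$ and then $j\to\infty$. Since $W=W^0+O(\lambda)$ by (3), the theorem follows. ∎

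## References

- **[BGS]** T. Bodineau, I. Gallagher, L. Saint-Raymond, *The Brownian motion as the limit of a deterministic system of hard-spheres*, Invent. Math. 203 (2016), 493–553.
- **[BGSS]** T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Long-time correlations for a hard-sphere gas at equilibrium*, arXiv:2012.03813.
- **[BNT]** V. Bonzom, V. Nador, A. Tanasa, *Diagrammatic proof of the large N melonic dominance in the SYK model*, arXiv:1808.10314.
- **[DH1]** Y. Deng, Z. Hani, *Full derivation of the wave kinetic equation*, Invent. Math. 233 (2023), 543–724.
- **[DH2]** Y. Deng, Z. Hani, *Long time justification of wave turbulence theory*, arXiv:2311.10082.
- **[EY]** L. Erdős, H.-T. Yau, *Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation*, Comm. Pure Appl. Math. 53 (2000), 667–735.
- **[LP]** J. Lukkarinen, S. Pirnes, *Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators*, arXiv:2610.31374.
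- **[LS09]** J. Lukkarinen, H. Spohn, *Not to normal order: notes on the kinetic limit for weakly interacting quantum fluids*, J. Stat. Phys. 134 (2009), 1133–1172.
- **[LS11]** J. Lukkarinen, H. Spohn, *Weakly nonlinear Schrödinger equation with random initial data*, Invent. Math. 183 (2011), 79–188.
- **[MNST]** P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran, *On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas*, arXiv:2605.13499.
- **[TT]** C. Thomassen, B. Toft, *Non-separating induced cycles in graphs*, J. Combin. Theory Ser. B 31 (1981), 199–224.
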